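# Pólya's inequalities for planar elastic bodies via Helmholtz decompositions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pólya's conjecture asserts that the leading term of Weyl's law bounds the Dirichlet counting function from above, and the Neumann counting function from below, at every frequency. We prove both inequalities for the Navier equations of isotropic elasticity in simply connected planar domains. The clamped body may be any such domain of finite area, and the traction-free body any bounded Lipschitz one. The constants are optimal. The proof starts from the Helmholtz decomposition, as analyzed by Domínguez and Turc [arXiv:2211.16168]. We show that the coupled boundary conditions for the two potentials close a unitary system of ordinary differential equations along the boundary. In the clamped case this system has positive curvature, and the monodromy method of Tang and Wang for membranes [arXiv:2610.13139] applies. In the traction-free case positivity is lost, and we replace it by a Gårding inequality for the monodromy.

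## 1. Introduction

The number of eigenfrequencies below $\omega$ of a planar isotropic elastic body $\Omega$ is asymptotic to $|\Omega|(k_p^2+k_s^2)/(4\pi)$, where $k_p$ and $k_s$ are the pressure and shear wave-numbers [17, 3]. For membranes, Pólya conjectured that the corresponding expression is a one-sided bound at every frequency. In elasticity the conjecture reads

$$N^{\rm D}(\omega)\ \le\ \frac{|\Omega|}{4\pi}\,(k_p^2+k_s^2)\ \le\ N^{\rm N}(\omega)\qquad\text{for all }\omega>0, \tag{1.1}$$

where $N^{\rm D}$ and $N^{\rm N}$ count the eigenfrequencies of the clamped and of the traction-free body.

For membranes, Pólya [13] and Kellner [8] proved the conjecture for tiling domains, and Filonov, Levitin, Polterovich and Sher [7] proved it for the disk. In general planar domains, the methods of Berezin, Li–Yau and Kröger [2, 9] lose a factor of two. Levine and Protter [10] extended the Li–Yau method to elasticity. Recently, Tang and Wang [14] proved the Dirichlet inequality for all bounded simply connected planar membranes. They attach a unitary monodromy operator to the boundary and follow its eigenphases. Baur [1] then turned their inequality into an exact formula. These scalar results do not give (1.1), because the boundary converts pressure and shear waves into each other. Comparison with the vector Laplacian, for example, replaces $k_p^2+k_s^2$ by $2k_s^2$. To our knowledge, both halves of (1.1) have been open outside the reach of the tiling argument.

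The Helmholtz decomposition rewrites the Navier equations as two Helmholtz equations coupled on the boundary, and has been used to build boundary integral equations [5, 4]. Domínguez and Turc [4] showed that the principal part of this coupling is nilpotent for both boundary conditions, so that lower order terms govern the problem. In the Dirichlet case, what survives the cancellation is a multiple of $k_p^2+k_s^2$. We use an exact form of this structure. The degenerate combinations are Cauchy–Riemann derivatives of the complex sums of the potentials. Separating them from the other derivatives leaves a closed transport equation along the boundary, and $k_p^2+k_s^2$ reappears as the trace of its curvature.

In this paper we prove (1.1) for simply connected domains (Theorems 4.2 and 4.5). The use of a monodromy, its monotonicity under domain growth and the link between its eigenphases and Dirichlet eigenvalues are due to Tang and Wang; see also [1], and [6] for a similar link in scattering theory. Subsection 4.1 follows their scheme, with all proofs given. Our contributions are the coupled transport system, the positivity of its curvature for all Lamé constants, and the treatment of the traction-free problem. That treatment also covers the Neumann membrane, a special case for which we claim no priority.

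The paper is organized as follows. Section 2 sets up the eigenvalue problems and the Helmholtz decomposition. Section 3 derives the transport system and the basic properties of its monodromy. Section 4 treats the Dirichlet problem (Subsection 4.1) and the Neumann problem (Subsection 4.2). Two standard approximation results are proved in the appendix.

## 2. Navier equations

Let $\mu>0$ and $\lambda+2\mu>0$. By a *solution* we mean a $\mathbb C^2$-valued field $\mathbf u$ with

$$\mu\Delta\mathbf u+(\lambda+\mu)\nabla\operatorname{div}\mathbf u+\omega^2\mathbf u=0 .$$

We write $z=x_1+ix_2$, $\partial=\partial_z$ and $\bar\partial=\partial_{\bar z}$, and we describe $\mathbf u$ by

$$w=(a,b),\qquad a=u_1+iu_2,\qquad b=u_1-iu_2 .$$

Then $\operatorname{div}\mathbf u=\partial a+\bar\partial b$ and $i\operatorname{curl}\mathbf u=\partial a-\bar\partial b$. For real $\gamma$, consider the energy density

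$$E_\gamma(\mathbf u)=(\lambda+2\mu-\gamma)|\operatorname{div}\mathbf u|^2+(\mu-\gamma)|\operatorname{curl}\mathbf u|^2+2\gamma\big(|\bar\partial a|^2+|\partial b|^2\big).$$

Let $Q_\gamma(\mathbf u,\mathbf u')$ be the sesquilinear form of $\int_\Omega (E_\gamma(\mathbf u)-\omega^2|\mathbf u|^2)$. Inner products are linear in the first argument. With $\Gamma=\partial\Omega$ positively oriented, set

$$\mathcal J(a):=\int_\Omega\big(|\partial a|^2-|\bar\partial a|^2\big)=\tfrac12\operatorname{Im}\oint_\Gamma\bar a\,da .$$

Then $\int E_\gamma=\int E_0-2\gamma(\mathcal J(a)-\mathcal J(b))$. On $H_0^1(\Omega)^2$ the energy is therefore independent of $\gamma$. Its eigenvalues $\Lambda_1^{\rm D}\le\Lambda_2^{\rm D}\le\cdots$ are the squared eigenfrequencies of the clamped body.

On $H^1(\Omega)^2$ we assume

$$\lambda+\mu\ge0,\qquad 0<\gamma\le\mu,\qquad \gamma<\lambda+2\mu, \tag{2.1}$$

and we denote the eigenvalues by $0=\Lambda_1^{\rm N}\le\Lambda_2^{\rm N}\le\cdots$. For $\gamma<\mu$, the density $E_\gamma$ dominates $|\nabla\mathbf u|^2$ up to a constant. For $\gamma=\mu$ it equals $2\mu|\boldsymbol\epsilon(\mathbf u)|^2+\lambda|\operatorname{div}\mathbf u|^2$, Korn's inequality applies, and we obtain the **traction-free problem**. For $\lambda=-\mu$ and $\gamma=\mu/2$ it equals $\mu|\nabla\mathbf u|^2$, and we obtain two copies of the Neumann Laplacian.

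Every solution has the Helmholtz decomposition

$$\mathbf u=\nabla u_p+(\partial_2u_s,-\partial_1u_s),\qquad u_p=-\frac{\operatorname{div}\mathbf u}{k_p^2},\qquad u_s=\frac{\operatorname{curl}\mathbf u}{k_s^2},$$

where $k_p^2=\omega^2/(\lambda+2\mu)$ and $k_s^2=\omega^2/\mu$. The potentials $u_p,u_s$ solve the Helmholtz equations with these wave-numbers, and

$$a=2\bar\partial(u_p-iu_s),\qquad b=2\partial(u_p+iu_s). \tag{2.2}$$

We call $\mathbf u$ a *Herglotz field* if both potentials are superpositions of plane waves with densities in $L^2(\mathbb S^1)$. Throughout,

$$M=\frac{\mu(\lambda+2\mu)}{\lambda+3\mu},\qquad k^2=k_p^2+k_s^2=\frac{\omega^2}{M},\qquad \alpha=\frac{k_p}k,\qquad\beta=\frac{k_s}k,\qquad\delta=\beta^2-\alpha^2 .$$

The numbers $\alpha,\beta,\delta$ do not depend on $\omega$, and $\alpha^2+\beta^2=1$.

**Remark 2.1.** Suppose $\mathbf u\in H_0^1(\Omega)^2$ and $Q_\gamma(\mathbf u,\mathbf u')=0$ for all $\mathbf u'$ smooth on $\overline\Omega$. The extension of $\mathbf u$ by zero is then a solution in the whole plane. It is analytic, so $\mathbf u=0$.

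## 3. Derivatives of the potentials and boundary transport

For $n\ge0$ define

$$p_n=k\Big(\frac{2\partial}{k_p}\Big)^nu_p,\quad p_{-n}=k\Big(\frac{-2\bar\partial}{k_p}\Big)^nu_p,\quad q_n=ik\Big(\frac{2\partial}{k_s}\Big)^nu_s,\quad q_{-n}=ik\Big(\frac{-2\bar\partial}{k_s}\Big)^nu_s .$$

The Helmholtz equations give, for all $n\in\mathbb Z$,

$$\tfrac2k\partial p_n=\alpha p_{n+1},\quad \tfrac2k\bar\partial p_n=-\alpha p_{n-1},\quad \tfrac2k\partial q_n=\beta q_{n+1},\quad \tfrac2k\bar\partial q_n=-\beta q_{n-1}. \tag{3.1}$$

By (2.2), $a=-\alpha p_{-1}+\beta q_{-1}$ and $b=\alpha p_1+\beta q_1$. We set

$$y_0=\frac{p_0-q_0}{\sqrt2},\qquad \tilde y_0=\frac{p_0+q_0}{\sqrt2},\qquad y_1=\beta p_1-\alpha q_1,$$

$$J=J(\mathbf u)=(y_0,y_1,p_2,q_2,p_3,q_3,\dots).$$

The quantities

$$Y=ky_0=-\frac1{\sqrt2}\Big(\frac{\operatorname{div}\mathbf u}{\alpha^2}+\frac{i\operatorname{curl}\mathbf u}{\beta^2}\Big),\qquad \tilde Y=k\tilde y_0=-\frac1{\sqrt2}\Big(\frac{\operatorname{div}\mathbf u}{\alpha^2}-\frac{i\operatorname{curl}\mathbf u}{\beta^2}\Big)$$

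are first order expressions in $\mathbf u$ whose coefficients do not depend on $k$. From (3.1),

$$\partial a=-\frac{Y-\delta\tilde Y}{2\sqrt2},\qquad \bar\partial b=-\frac{\tilde Y-\delta Y}{2\sqrt2},\qquad \bar\partial Y=\frac{k^2a}{2\sqrt2},\qquad \partial\tilde Y=\frac{k^2b}{2\sqrt2}. \tag{3.2}$$

**Remark 3.1.** For a Herglotz field, $p_n(z)$ and $q_n(z)$ are, up to constants, the Fourier coefficients of the translated densities. Hence $J$ is a smooth function with values in $H=\ell^2$. Moreover,

$$p_n(\bar{\mathbf u})=(-1)^n\overline{p_{-n}(\mathbf u)},\qquad q_n(\bar{\mathbf u})=-(-1)^n\overline{q_{-n}(\mathbf u)} .$$

So the triple $(w,J(\mathbf u),\overline{J(\bar{\mathbf u})})$ arises from $(p_n,q_n)_{n\in\mathbb Z}$ by sign changes and by orthogonal changes of basis at the levels $n=-1,0,1$. Its value at one point can be prescribed freely, and this value determines the Herglotz field.

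Let $e_0=(1,0,0,\dots)$ and $e=(0,0,\alpha^2,\beta^2,0,\dots)$. Define a bounded operator on $H$ by

$$BJ=\big(\sqrt2\alpha\beta\,y_1,\ \alpha\beta(p_2-q_2),\ \alpha p_3,\ \beta q_3,\ \alpha p_4,\ \beta q_4,\dots\big),$$

and define the one-forms

$$\mathcal A=\frac k2(B\,dz-B^*d\bar z),\qquad \mathcal Cw=\frac k2\Big(\frac{a\,d\bar z-\delta b\,dz}{\sqrt2}\,e_0-b\,d\bar z\,e\Big),$$

$$\rho=\Big(\frac{\delta\tilde Y}{2\sqrt2}\,dz+\bar\partial a\,d\bar z,\ -\frac{\tilde Y}{2\sqrt2}\,d\bar z\Big).$$

One-forms are evaluated on real tangent vectors, so $\mathcal A$ is skew-adjoint. Along a curve we identify them with their densities with respect to arc length $\sigma$.

**Proposition 3.2.** *Every Herglotz field satisfies*

$$dJ=\mathcal AJ+\mathcal Cw,\qquad dw=-\mathcal C^*J+\rho,\qquad |\rho|\le Ck\|J(\bar{\mathbf u})\|. \tag{3.3}$$

*Moreover,*

$$R:=BB^*-B^*B=2\alpha^2\beta^2\,e_0e_0^*+ee^*\ \ge0,\qquad \operatorname{tr}R=1. \tag{3.4}$$

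*Proof.* Since $p_1=\alpha b+\beta y_1$ and $q_1=\beta b-\alpha y_1$, the relations (3.1) give

$$\begin{aligned}
\tfrac2k\partial y_0&=\sqrt2\alpha\beta y_1-\tfrac{\delta}{\sqrt2}b, & \tfrac2k\bar\partial y_0&=\tfrac1{\sqrt2}a,\\
\tfrac2k\partial y_1&=\alpha\beta(p_2-q_2), & \tfrac2k\bar\partial y_1&=-\sqrt2\alpha\beta y_0,\\
\tfrac2k\bar\partial p_2&=-\alpha\beta y_1-\alpha^2b, & \tfrac2k\bar\partial q_2&=\alpha\beta y_1-\beta^2b .
\end{aligned}$$

Together with (3.1) for the remaining entries, this is the first equation in (3.3). Next, $\frac2k\partial b=\langle J,e\rangle$, and therefore

$$\mathcal C^*J=\Big(\frac{Y}{2\sqrt2}\,dz,\ -\frac{\delta Y}{2\sqrt2}\,d\bar z-\partial b\,dz\Big).$$

The second equation now follows from (3.2). The functions $\tilde Y$ and $\bar\partial a$ are the conjugates of $Y$ and $\partial b$ computed for $\bar{\mathbf u}$, which gives the bound on $\rho$.

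The operator $R$ preserves each level. It equals $2\alpha^2\beta^2$ on $y_0$, and it vanishes on $y_1$ and on the levels $n\ge3$. On $(p_2,q_2)$ it equals

$$\begin{bmatrix}\alpha^2&0\\0&\beta^2\end{bmatrix}-\alpha^2\beta^2\begin{bmatrix}1&-1\\-1&1\end{bmatrix}=\begin{bmatrix}\alpha^4&\alpha^2\beta^2\\\alpha^2\beta^2&\beta^4\end{bmatrix}.$$

Its trace is $(\alpha^2+\beta^2)^2=1$. $\square$

The traction can be expressed in the same variables. Put $\tau=\gamma/(2M)$, $S=\operatorname{diag}(\tau,1-\tau)$, and

$$g=g(\mathbf u):=S\,dw+\mathcal C^*J=(S-I)\,dw+\rho=\Big(\tau\,da+\frac{Y\,dz}{2\sqrt2},\ -\tau\,db-\frac{\tilde Y\,d\bar z}{2\sqrt2}\Big). \tag{3.5}$$

**Proposition 3.3.** *Let $\Omega$ be a smooth bounded domain, $\mathbf u$ a solution smooth on $\overline\Omega$, and $\mathbf u'\in H^1(\Omega)^2$. Then*

$$Q_\gamma(\mathbf u,\mathbf u')=2iM\oint_\Gamma\langle g,w'\rangle, \tag{3.6}$$

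$$\operatorname{Im}\oint_\Gamma\langle\mathcal Cw,J\rangle=D_\Omega(\mathbf u):=\int_\Omega\Big(\alpha^2\beta^2|Y|^2+2|\partial b|^2-\frac{k^2}2|\mathbf u|^2\Big). \tag{3.7}$$

Only the first four entries of $J$ occur here, so $\mathbf u$ need not be a Herglotz field.

*Proof.* By density we may take $\mathbf u'$ smooth. Since $\lambda+2\mu=M/\alpha^2$ and $\mu=M/\beta^2$, the polarization of $E_0$ is

$$-\sqrt2M\big(Y\,\bar\partial\bar a'+\tilde Y\,\partial\bar b'\big).$$

Integrate by parts, using $\int_\Omega\bar\partial f=\frac1{2i}\oint f\,dz$ and $\int_\Omega\partial f=-\frac1{2i}\oint f\,d\bar z$. By (3.2), the interior terms cancel against $\omega^2\mathbf u\cdot\bar{\mathbf u}'=\frac12Mk^2(a\bar a'+b\bar b')$. This proves (3.6) for $\gamma=0$. The null Lagrangian adds $i\gamma\oint(\bar a'da-\bar b'db)$, which gives the general case.

For $\gamma=0$, equations (3.5) and (3.6) show that the left side of (3.7) equals $Q_0(\mathbf u,\mathbf u)/(2M)+2\mathcal J(b)$. Here

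$$E_0=Mk^2(\alpha^2|p_0|^2+\beta^2|q_0|^2),\qquad \bar\partial b=-\tfrac k2(\alpha^2p_0+\beta^2q_0).$$

It remains to use $\alpha^2|p_0|^2+\beta^2|q_0|^2-|\alpha^2p_0+\beta^2q_0|^2=2\alpha^2\beta^2|y_0|^2$. $\square$

The next two lemmas hold for any bounded operator $B$ such that $R=[B,B^*]$ has finite rank and trace one. Let $\Gamma$ be a smooth Jordan curve of length $L$, parametrized from a base point $z_0$. Let $W(\sigma)$ be the unitary solution of $W'=\mathcal AW$ with $W(0)=I$. We call $V=W(L)^{-1}$ the *monodromy* of $\Gamma$.

**Lemma 3.4.** *Let $\Psi$ be a conformal map of the unit disk, and let $\Omega_r=\Psi(\{|\zeta|<r\})$. The monodromy of $\partial\Omega_r$ is unitarily equivalent to an operator $V_r$ satisfying*

$$V_0=I,\qquad \frac{dV_r}{dr}=iP_rV_r,\qquad \operatorname{tr}P_r=\frac{k^2}2\frac{d|\Omega_r|}{dr}.$$

*The operator $P_r$ is self-adjoint and depends continuously on $(r,k)$ in trace norm. If $R\ge0$, then $P_r\ge0$.*

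*Proof.* Put $z=\Psi(re^{it})$, and let $\mathcal A_r,\mathcal A_t$ be the components of $\mathcal A$. Let $X(r,t)$ be the transport from $\Psi(0)$ along $t=0$ and then along the curve of constant $r$. Set $V_r=X(r,2\pi)^{-1}X(r,0)$.

The operator $K=X^{-1}(\partial_rX-\mathcal A_rX)$ vanishes at $t=0$. Since $\partial_r\mathcal A_t=\partial_t\mathcal A_r$,

$$\partial_tK=X^{-1}[\mathcal A_t,\mathcal A_r]X=-\frac{ik^2}2\,r|\Psi'|^2X^{-1}RX .$$

Differentiating $V_r$ gives $dV_r/dr=-K(r,2\pi)V_r$. The lemma therefore holds with

$$P_r=\frac{k^2}2\int_0^{2\pi}X^{-1}RX\,r|\Psi'|^2\,dt .\qquad\square$$

The Riemann map of a smooth Jordan domain is smooth up to the boundary, so in that case we may take $r=1$. It follows that $V-I$ is trace class and continuous in $k$ in trace norm, and that

$$\det V=\exp(ik^2|\Omega|/2). \tag{3.8}$$

We write the eigenvalues of $V$ other than $1$ as $e^{i\theta_j}$ with $0<\theta_j<2\pi$, repeated with multiplicity. We call the $\theta_j$ the *phases* of $V$.

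**Lemma 3.5.** *Let $F$ be a $C^1$ periodic solution of $F'=\mathcal AF+f$ on $\Gamma$, and let $x=F(0)$. Then*

$$\|(V-I)x\|\le\|f\|_{L^1},\qquad \Big|\operatorname{Im}\langle Vx,x\rangle-\operatorname{Im}\oint_\Gamma\langle f,F\rangle\Big|\le\|f\|_{L^1}^2 .$$

*Proof.* The function $G=W^{-1}F$ satisfies $G'=W^{-1}f$, $G(0)=x$ and $G(L)=Vx$. This gives the first bound. The second follows from

$$\langle(V-I)x,x\rangle=\int\langle G',G\rangle-\int\langle G',G-G(0)\rangle .\qquad\square$$

## 4. Eigenvalue bounds

### 4.1 Dirichlet problem

Fix $\omega>0$, and let $\Omega_r$ and $V_r$ be as in Lemma 3.4, with the operator $B$ of Proposition 3.2. We first show that each clamped eigenfunction drives a phase up to $2\pi$.

**Lemma 4.1.** *Suppose that $\omega^2$ is a Dirichlet eigenvalue of multiplicity $m$ in $\Omega_{r_0}$, where $0<r_0<1$. For small $h>0$, the operator $V_{r_0-h}$ has at least $m$ phases in $(2\pi-Ch,2\pi)$.*

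*Proof.* The eigenspace $\mathcal E$ consists of fields smooth up to the boundary. Fix a norm on it. By (3.7), $D_{\Omega_{r_0}}$ vanishes on $\mathcal E$.

The boundary integral of $\alpha^2\beta^2|Y|^2+2|\partial b|^2$ is positive definite on $\mathcal E$. Indeed, suppose that $Y=\partial b=0$ on the boundary. Since $b=0$ there, also $\bar\partial b=0$. Then (3.2) gives $\tilde Y=0$ and $\partial a=0$. Since $a=0$ there too, $\nabla\mathbf u=0$ on the boundary, and $\mathbf u=0$ by Remark 2.1.

Let $r=r_0-h$. Removing the shell $\Omega_{r_0}\setminus\Omega_r$ gives

$$D_{\Omega_r}(\mathbf u)\le-ch\|\mathbf u\|^2,\qquad \sup_{\partial\Omega_r}|w|\le Ch\|\mathbf u\|\qquad(\mathbf u\in\mathcal E).$$

By Lemma A.1 and interior regularity, there is a linear map $\mathbf u\mapsto\mathbf v$ from $\mathcal E$ to Herglotz fields with $\|\mathbf u-\mathbf v\|_{C^1(\overline{\Omega_r})}\le h^2\|\mathbf u\|$. Apply Lemma 3.5 on $\partial\Omega_r$ to $F=J(\mathbf v)$, and use (3.3) and (3.7). For $x=J(\mathbf v)(z_0)$ and small $h$ we obtain

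$$\|(V-I)x\|\le Ch\|\mathbf u\|,\qquad\operatorname{Im}\langle Vx,x\rangle\le-\tfrac c2h\|\mathbf u\|^2 .$$

In particular, $\mathbf u\mapsto x$ is injective. For some $c'>0$, the compact operator

$$\operatorname{Im}V+\frac{c'}h(V-I)^*(V-I)$$

is therefore negative definite on a subspace of dimension $m$. Its eigenvalues are $\sin\theta_j+(4c'/h)\sin^2(\theta_j/2)$. Such a number is negative exactly when $\cot(\theta_j/2)<-2c'/h$. $\square$

**Theorem 4.2.** *Let $\mu>0$ and $\lambda+2\mu>0$, and let $\Omega\subset\mathbb R^2$ be a simply connected domain of finite area. Then*

$$\Lambda_j^{\rm D}\ \ge\ \frac{\mu(\lambda+2\mu)}{\lambda+3\mu}\,\frac{4\pi j}{|\Omega|},\qquad j\ge1 .$$

*Proof.* Let $\Psi$ be a Riemann map onto $\Omega$. Let $\Theta(r)\in[0,\infty]$ be the sum of the phases of $V_r$. We first show that

$$\Phi(r):=\tfrac12k^2|\Omega_r|-\Theta(r)$$

is finite and nondecreasing.

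Choose a smooth function $\eta_\varepsilon\ge0$ with integral one and support in $(2\pi-\varepsilon,2\pi)$. The function

$$\chi_\varepsilon(\theta)=\theta-2\pi\int_0^\theta\eta_\varepsilon,\qquad 0\le\theta\le2\pi,$$

is smooth on the circle, vanishes at $0$, and satisfies $\chi_\varepsilon'\le1$. We regard it as a function of $e^{i\theta}$. Expanding it in a Fourier series, and using Lemma 3.4 and (3.4), we get

$$\frac d{dr}\operatorname{tr}\chi_\varepsilon(V_r)=\operatorname{tr}\big(P_r\chi_\varepsilon'(V_r)\big)\le\operatorname{tr}P_r .$$

Thus $\frac12k^2|\Omega_r|-\operatorname{tr}\chi_\varepsilon(V_r)$ is nondecreasing and vanishes at $r=0$. We have $\theta-2\pi\le\chi_\varepsilon(\theta)\le\theta$, with $\chi_\varepsilon(\theta)=\theta$ for $\theta\le2\pi-\varepsilon$. Since $V_r-I$ is trace class, $\operatorname{tr}\chi_\varepsilon(V_r)\to\Theta(r)$ as $\varepsilon\to0$. This proves the claim, with $\Phi(0)=0$.

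Let $r_0$ and $m$ be as in Lemma 4.1. Each phase of $V_{r_0}$ persists, with its multiplicity, for $r$ near $r_0$. As $r\uparrow r_0$, at least $m$ further phases tend to $2\pi$. Therefore

$$\liminf_{r\uparrow r_0}\Theta(r)\ge\Theta(r_0)+2\pi m,\qquad\text{that is,}\qquad \Phi(r_0)-\Phi(r_0^-)\ge2\pi m .$$

Now fix $r<1$ and take $\omega^2=\Lambda_j^{\rm D}(\Omega_r)$. For $i\le j$, the function $r'\mapsto\Lambda_i^{\rm D}(\Omega_{r'})$ is continuous and tends to infinity as $r'\to0$. It therefore takes the value $\omega^2$ at some $r_i\le r$. Adding the jumps of $\Phi$ at the distinct points among the $r_i$ gives

$$2\pi j\le\Phi(r)\le\tfrac12k^2|\Omega_r|\le\frac{\Lambda_j^{\rm D}(\Omega_r)\,|\Omega|}{2M}.$$

Finally, $\Lambda_j^{\rm D}(\Omega_r)\to\Lambda_j^{\rm D}(\Omega)$ as $r\to1$, by the min-max principle and the density of compactly supported fields. $\square$

### 4.2 Neumann problem

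Assume (2.1), and let $\Omega$ be a smooth Jordan domain. Then $\delta\ge0$, $0<\tau<1$, and $\tau\le1/(2\beta^2)=1/(1+\delta)$. Consequently

$$\kappa:=\frac{1-\tau}{\tau}-\frac{\tau\delta^2}{1-\tau}\ \ge0 .$$

Equality holds exactly when $\gamma=\mu$, and in that case $\delta>0$.

#### 4.2.1 The enlarged system

We add the displacement to the transported variables. Equip $\widehat H=\mathbb C^2\oplus H$ with the inner product $\langle Sw,w'\rangle+\langle J,J'\rangle$, and define

$$\widehat{\mathcal A}(w,J)=(-S^{-1}\mathcal C^*J,\ \mathcal Cw+\mathcal AJ).$$

This one-form is skew-adjoint. It equals $\frac k2(\widehat B\,dz-\widehat B^*d\bar z)$, where $\widehat B$ is independent of $k$ and differs from $0\oplus B$ by an operator of finite rank. Hence $[\widehat B,\widehat B^*]$ has finite rank and trace one, although it need not be positive. Lemmas 3.4 and 3.5 and formula (3.8) apply to the corresponding transport $\widehat W$ and monodromy $\widehat V=\widehat V(k)$.

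By (3.3) and (3.5), a Herglotz field gives two forced solutions. The first is $\widehat J=(w,J)$, with

$$d\widehat J-\widehat{\mathcal A}\widehat J=(S^{-1}g,0). \tag{4.1}$$

The second is $F=(S^{-1}w,J)$, with

$$dF-\widehat{\mathcal A}F=f:=\big(S^{-1}\rho,\ \mathcal C(I-S^{-1})w\big). \tag{4.2}$$

The forcing in (4.1) is the traction. The forcing in (4.2) can be made of lower order, as follows.

Given $x\in\widehat H$, let $\mathbf u_x$ be the Herglotz field with $F(z_0)=x$ and $J(\bar{\mathbf u}_x)(z_0)=0$. By Remark 3.1, the map $x\mapsto\mathbf u_x$ is well defined, linear and injective. The second condition selects a one-sided expansion, in the spirit of Vekua [15]. Integrating (3.3) for $\bar{\mathbf u}_x$ along $\Gamma$ gives

$$\|J(\bar{\mathbf u}_x)(\sigma)\|\le Ck\int_0^\sigma|w|,\qquad|\rho(\sigma)|\le Ck^2\int_0^\sigma|w| . \tag{4.3}$$

In the next lemma, norms of functions without a subscript are $L^2(\Omega)$ norms.

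**Lemma 4.3.** *For every $k_*>0$ there is a constant $C$ with the following property. If $0<k\le k_*$ and $\operatorname{Im}\langle\widehat Vx,x\rangle\ge0$, then $\mathbf u=\mathbf u_x$ satisfies*

$$\|\mathbf u\|_{H^1(\Omega)}\le C\|\mathbf u\|,\qquad \operatorname{Im}\langle\widehat Vx,x\rangle\le C\|\mathbf u\|^2, \tag{4.4}$$

$$\|\tilde Y\|^2+\|\bar\partial a\|^2+\|\partial b\|^2+\kappa\|Y\|^2\le Ck\|\mathbf u\|^2 . \tag{4.5}$$

*Proof.* Put $n=\|w\|_{L^2(\Gamma)}+\|\mathbf u\|$. Identity (3.7) for $\bar{\mathbf u}$, combined with (4.3), gives

$$\|\tilde Y\|+\|\bar\partial a\|\le Ckn . \tag{4.6}$$

By (4.2) and the relation $\mathcal C^*J=\rho-dw$,

$$\langle f,F\rangle=\langle\rho,S^{-1}w\rangle+\langle(I-S^{-1})w,\rho-dw\rangle .$$

Also $\|f\|_{L^1}\le Ckn$. Lemma 3.5 and (4.3) therefore yield

$$\operatorname{Im}\langle\widehat Vx,x\rangle=-2\Big(\frac{1-\tau}\tau\mathcal J(a)+\frac\tau{1-\tau}\mathcal J(b)\Big)+O(k^2n^2).$$

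Substituting (3.2) and (4.6), we find

$$\operatorname{Im}\langle\widehat Vx,x\rangle=-\frac{2\tau}{1-\tau}\|\partial b\|^2-\frac\kappa4\|Y\|^2+O\big(kn\|Y\|+k^2n^2\big). \tag{4.7}$$

The left side is nonnegative, so

$$\|\partial b\|^2+\kappa\|Y\|^2\le C(kn\|Y\|+k^2n^2). \tag{4.8}$$

If $\kappa>0$, this gives $\|Y\|\le Cn$.

In the traction-free case $\kappa=0$ we use Nečas' inequality [11], valid in every bounded Lipschitz domain:

$$\|Y\|\le C(\|Y\|_{H^{-1}}+\|\nabla Y\|_{H^{-1}}).$$

By (3.2),

$$\delta\,\partial Y=2\sqrt2\,\bar\partial(\partial b)+\frac{k^2b}{2\sqrt2},\qquad\bar\partial Y=\frac{k^2a}{2\sqrt2}.$$

Since $Y$ is of first order in $\mathbf u$, we also have $\|Y\|_{H^{-1}}\le C\|\mathbf u\|$. As $\delta>0$, we obtain $\|Y\|\le C(\|\partial b\|+\|\mathbf u\|)$. Together with (4.8), this again gives $\|Y\|\le Cn$.

In both cases (3.2), (4.6) and (4.8) imply $\|\mathbf u\|_{H^1}\le Cn$. The trace inequality $\|w\|_{L^2(\Gamma)}\le\varepsilon\|\mathbf u\|_{H^1}+C_\varepsilon\|\mathbf u\|$ then gives $n\le C\|\mathbf u\|$. The assertions follow from (4.6)–(4.8). $\square$

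#### 4.2.2 Counting the phases

For $k_0\ge0$, let $m(k_0)$ be the multiplicity of $Mk_0^2$ as a Neumann eigenvalue. It is zero if $Mk_0^2$ is not an eigenvalue.

**Proposition 4.4.** *For every $k_0\ge0$ there is $\varepsilon>0$ such that $\widehat V(k)$ has at most $m(k_0)$ phases in $(0,\varepsilon)$ whenever $k>0$ and $|k-k_0|<\varepsilon$.*

*Proof.* Write $m=m(k_0)$ and suppose that the assertion fails. Then there are $k_\nu\to k_0$, $\varepsilon_\nu\to0$, and subspaces $X_\nu$ of dimension $m+1$ spanned by eigenvectors of $\widehat V_\nu=\widehat V(k_\nu)$ with phases in $(0,\varepsilon_\nu)$. On $X_\nu$,

$$\operatorname{Im}\langle\widehat V_\nu x,x\rangle\ge\tfrac12\cot(\varepsilon_\nu/2)\,\|(\widehat V_\nu-I)x\|^2 . \tag{4.9}$$

Choose $L^2(\Omega)$-orthonormal bases of the spaces $\{\mathbf u_x:x\in X_\nu\}$. By (4.4), along a subsequence they converge weakly in $H^1(\Omega)$ and strongly in $L^2(\Omega)$ and $L^2(\Gamma)$. The limits span a space $\mathcal U$ of dimension $m+1$. For $\mathbf u\in\mathcal U$, let $\mathbf u_\nu=\mathbf u_{x_\nu}$ be the approximating sequence with the same coefficients.

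*Case $k_0=0$.* By (4.5), every $\mathbf u\in\mathcal U$ satisfies

$$\tilde Y=\bar\partial a=\partial b=\kappa Y=0 .$$

By (3.2), $\partial a=-Y/(2\sqrt2)$ and $\bar\partial b=\delta Y/(2\sqrt2)$. If $\kappa>0$, then $\mathbf u$ is constant, so $\dim\mathcal U\le2\le m$.

If $\kappa=0$, then $\delta>0$. Since $a$ is holomorphic and $b$ is antiholomorphic, $Y$ is both, and hence constant. Thus $\dim\mathcal U\le3$. Here $\gamma=\mu$, and the rigid motions give $m\ge3$. Either way we have a contradiction.

*Case $k_0>0$.* By (4.4) and (4.9), $(\widehat V_\nu-I)x_\nu\to0$. Write

$$F_\nu(\sigma)=\widehat W_\nu(\sigma)x_\nu+G_\nu(\sigma),\qquad G_\nu(\sigma)=\widehat W_\nu(\sigma)\int_0^\sigma\widehat W_\nu^{-1}f_\nu .$$

The function $J(\bar{\mathbf u}_\nu)$ solves (3.3) with zero initial value, and its forcing converges in $L^2(\Gamma)$. It therefore converges uniformly on $[0,L]$, and so does $\rho_\nu$. It follows that $f_\nu$ converges in $L^2$, and that $G_\nu$ converges in $H^1(0,L)$ to a limit $G$.

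We have $G(0)=0$ and $G(L)=\lim(I-\widehat W_\nu(L))x_\nu=0$, so $G\in H^1(\Gamma)$. Let $\zeta_\nu$ be the $\mathbb C^2$-component of $\widehat W_\nu(\sigma)x_\nu$, and let $G^0$ be that of $G$. Then

$$\zeta_\nu\to\zeta:=S^{-1}w-G^0\quad\text{in }L^2(\Gamma),\qquad\zeta\in H^{1/2}(\Gamma)^2 .$$

The map $\mathbf u\mapsto\zeta$ is linear on $\mathcal U$. We show that it is injective and takes values in a space of dimension at most $m$.

Suppose that $\zeta=0$. By (4.2) and (4.3), $\|G(\sigma)\|\le C\int_0^\sigma|w|$. Hence $|w(\sigma)|\le C\int_0^\sigma|w|$, and Gronwall's lemma gives $w=0$ on $\Gamma$. Then $\rho_\nu\to0$ by (4.3), and

$$g(\mathbf u_\nu)=(S-I)\,dw_\nu+\rho_\nu\to0$$

in distributions on $\Gamma$. Passing to the limit in (3.6) and using Remark 2.1, we get $\mathbf u=0$. This proves injectivity.

Next, let $\mathbf v$ be a Herglotz field at $k_0$, and let $\mathbf v_\nu$ be the Herglotz field at $k_\nu$ with the same densities. By (4.1) and skew-adjointness,

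$$d\langle\widehat W_\nu x_\nu,\widehat J(\mathbf v_\nu)\rangle=\langle\zeta_\nu,g(\mathbf v_\nu)\rangle .$$

Integration over $\Gamma$ gives

$$\oint_\Gamma\langle\zeta_\nu,g(\mathbf v_\nu)\rangle=\big\langle(\widehat W_\nu(L)-I)x_\nu,\ \widehat J(\mathbf v_\nu)(z_0)\big\rangle\to0 .$$

Let $\mathbf u'\in H^1(\Omega)^2$ have trace $w'=\zeta$. By (3.6), $Q_\gamma(\mathbf v,\mathbf u')=0$ at the frequency $\omega^2=Mk_0^2$. By Lemma A.1, this extends to all solutions $\mathbf v\in H^1(\Omega)^2$.

Let $T$ be the space of traces of Neumann eigenfunctions at this frequency. By the Fredholm alternative, every continuous antilinear functional on $H^{1/2}(\Gamma)^2$ that vanishes on $T$ has the form $Q_\gamma(\mathbf v,\cdot)$ for some solution $\mathbf v$. All these functionals vanish on $\zeta$, so $\zeta\in T$. We conclude that $m+1\le\dim T\le m$, a contradiction. $\square$

**Theorem 4.5.** *Assume (2.1), and let $\Omega\subset\mathbb R^2$ be a bounded simply connected Lipschitz domain. Then*

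$$\Lambda_{j+1}^{\rm N}\ \le\ \frac{\mu(\lambda+2\mu)}{\lambda+3\mu}\,\frac{4\pi j}{|\Omega|},\qquad j\ge0 .$$

*In particular, this holds for the traction-free body whenever $\mu>0$ and $\lambda+\mu>0$.*

*Proof.* By Lemma A.2 we may assume that $\Omega$ is smooth. By Proposition 4.4, the phases of $\widehat V(k)$ can accumulate only at $2\pi$. Since $\widehat V(k)-I$ is trace class, the number

$$\mathcal N(k):=\frac{k^2|\Omega|}{4\pi}+\frac1{2\pi}\sum_j\big(2\pi-\theta_j(k)\big)$$

is finite. By (3.8) it is an integer.

Fix $k_0\ge0$, and take $\varepsilon$ from Proposition 4.4. Choose $\varepsilon'\in(0,\varepsilon)$ that is not a phase of $\widehat V(k_0)$, and use the branch of the argument with values in $(\varepsilon'-2\pi,\varepsilon')$. Let $s(k)$ be the number of phases in $(0,\varepsilon')$. For $k$ near $k_0$,

$$\mathcal N(k)-s(k)=\frac{k^2|\Omega|}{4\pi}-\frac1{2\pi}\operatorname{tr}\arg\widehat V(k),\qquad0\le s(k)\le m(k_0).$$

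The right side of the equation is continuous in $k$, because $\widehat V-I$ is continuous in trace norm. It is an integer, so it is constant near $k_0$. For $k_0=0$ the constant is zero, since $\widehat V(0)=I$.

It follows that $\mathcal N(0^+)\le m(0)$, that $\mathcal N$ is locally constant where $m=0$, and that $\mathcal N$ increases by at most $m(k_0)$ across any $k_0>0$. Whenever $m(k)=0$, we therefore have

$$\frac{k^2|\Omega|}{4\pi}\le\mathcal N(k)\le\#\{i:\Lambda_i^{\rm N}<Mk^2\}.$$

If $\Lambda_{j+1}^{\rm N}>0$, let $Mk^2$ increase to $\Lambda_{j+1}^{\rm N}$. The right side is at most $j$, which gives the result. If $\Lambda_{j+1}^{\rm N}=0$, there is nothing to prove. $\square$

## 5. Conclusions

Theorems 4.2 and 4.5 establish (1.1). For every bounded simply connected Lipschitz body with $\mu>0$ and $\lambda+\mu>0$, the traction-free and clamped eigenvalues satisfy

$$\Lambda_{j+1}^{\rm N}\ \le\ \frac{\mu(\lambda+2\mu)}{\lambda+3\mu}\,\frac{4\pi j}{|\Omega|}\ \le\ \Lambda_j^{\rm D},\qquad j\ge1 .$$

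By Weyl's law, the constant cannot be improved on either side. Simple connectivity enters through the Riemann map and the density of Herglotz fields, and the proof uses the complex structure of the plane throughout. Bodies with holes and three dimensional bodies are not covered.

## Appendix A. Approximation of fields and domains

**Lemma A.1.** *Let $\Omega$ be a smooth Jordan domain and $\omega>0$. Herglotz fields are dense, in the $H^1(\Omega)$ norm, in the space of $H^1$ solutions in $\Omega$.*

*Proof.* A continuous functional on $H^1(\Omega)^2$ is a distribution $\mathbf f\in H^{-1}(\mathbb R^2)^2$ supported in $\overline\Omega$. Suppose it annihilates all Herglotz fields. It then annihilates all plane pressure and shear waves.

Let $\mathbf v\in H^1_{\rm loc}$ be the convolution of $\mathbf f$ with the outgoing Navier fundamental solution. Both far field patterns of $\mathbf v$ vanish. Apply Rellich's lemma to its two potentials. Since the exterior of $\Omega$ is connected, analyticity gives $\mathbf v=0$ there. Hence $\mathbf v\in H_0^1(\Omega)^2$.

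For a solution $\mathbf u\in H^1(\Omega)^2$, the value of $\mathbf f$ on $\mathbf u$ is, up to sign, $Q_0(\mathbf u,\bar{\mathbf v})=0$. The Hahn–Banach theorem completes the proof. $\square$

**Lemma A.2.** *Assume (2.1), and let $\Omega$ be a bounded simply connected Lipschitz domain. There are smooth Jordan domains $\Omega_\nu$ with $|\Omega_\nu|\to|\Omega|$ and*

$$\Lambda_j^{\rm N}(\Omega)\le\liminf_\nu\Lambda_j^{\rm N}(\Omega_\nu)\qquad\text{for every }j .$$

*Proof.* There are smooth domains $\Omega_\nu$ increasing to $\Omega$, with uniformly bounded Lipschitz character and with boundaries homeomorphic to $\partial\Omega$ [16, Theorem 1.12]. They are Jordan domains. Korn's inequality [12] and the $H^1$ extension theorem hold on them with uniform constants.

Pass to a subsequence along which $\Lambda_j^{\rm N}(\Omega_\nu)$ tends to its lower limit, which we may assume finite. The first $j$ orthonormal eigenfunctions of $\Omega_\nu$ then have extensions bounded in $H^1(\mathbb R^2)^2$. Along a further subsequence these converge weakly in $H^1$ and strongly in $L^2(\Omega)$. Since $|\Omega\setminus\Omega_\nu|\to0$, the limits are orthonormal in $L^2(\Omega)$.

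The density $E_\gamma$ is a nonnegative quadratic form. Apply weak lower semicontinuity on each fixed $\Omega_{\nu'}$, and then let $\nu'\to\infty$. Every normalized combination of the limits has energy at most $\liminf_\nu\Lambda_j^{\rm N}(\Omega_\nu)$, and the min-max principle gives the result. $\square$
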